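\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Simon's $L^2$ condition for random potentials]{Almost sure absolutely continuous spectrum under Simon's $L^2$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

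\begin{abstract}
Simon conjectured that $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$ whenever $d\geq2$ and $\int_{\R^d}V^2\jp{x}^{1-d}\,dx<\infty$. Becker and Yang recently disproved this. We show that the conjecture holds almost surely for Anderson-type potentials that tend to zero at infinity, in every dimension $d\geq 2$ and at every coupling constant. No rate of pointwise decay is needed. We also construct the wave operators for the associated wave equation, and show that for radially decreasing envelopes they exist precisely when Simon's condition holds.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Schr\"odinger operators
\[
H=-\Delta+V\quad\text{on}\quad L^2(\R^d),\qquad d\geq2,
\]
where $V$ is real, bounded, and tends to zero at infinity. The essential spectrum of $H$ is $[0,\infty)$. We ask when the absolutely continuous (a.c.) spectrum of $-\Delta$ survives the perturbation. We first recall what is known; the survey \cite{DenSurvey} gives a fuller account of the earlier work.

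\subsection*{Deterministic potentials} In one dimension, Deift and Killip \cite{DK} proved that the a.c.\ spectrum survives when $V\in L^2$. Simon \cite{Simon} conjectured that in dimensions $d\geq2$ the condition
\begin{equation}\label{simon}
\int_{\R^d}V(x)^2\jp{x}^{1-d}\,dx<\infty
\end{equation}
implies that $H$ has a.c.\ spectrum of infinite multiplicity on $[0,\infty)$. Condition \eqref{simon} controls $V^2$ along rays only on average over directions. It allows $V$ to decay very slowly along some rays, and it holds for every bounded $V\in L^q$ with $q<2d$. The conjecture was disproved by Becker and Yang \cite{BY}.

\subsection*{Random potentials} It remains to ask whether the conjecture is true for typical potentials. The standard model is
\begin{equation}\label{anderson}
V^\omega(x)=\sum_{n\in\Z^d}g_n(\omega)\,v_n\,\varphi(x-n),
\end{equation}
with independent centered $g_n$, a bump $\varphi$, and a deterministic envelope $v_n$. In one dimension, $\ell^2$ is the dividing line for such models \cite{KLS}. In higher dimensions, a.c.\ spectrum is known when $|v_n|\lesssim\jp{n}^{-\alpha}$, for $\alpha>\frac34$ by Rodnianski and Schlag \cite{RS}, and for $\alpha>\frac12$ by Bourgain \cite{B1} on $\Z^2$ and by Denisov \cite{Den04} on $\R^3$. Frank and Safronov \cite{FS} treated a class with decay stronger than \eqref{simon}. Slower power decay on high-dimensional lattices is studied in \cite{B2}, and a.c.\ spectrum for the stationary Anderson model on $\Z^d$, $d\geq3$, at weak disorder is obtained in the preprint \cite{OA}. These results do not cover general envelopes satisfying \eqref{simon}.

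The closest results to ours are those of Denisov \cite{Den08} and Safronov \cite{Saf1, Saf2}. They obtain a.c.\ spectrum of $-\Delta+\lambda V$ for oscillating $V$, in Safronov's case under integral conditions of the type \eqref{simon}, for \emph{almost every} coupling constant $\lambda$. The exceptional set of $\lambda$ is not identified, so these theorems do not decide the question for any prescribed model \eqref{anderson}.

\subsection*{Main result} We use the physical-space randomization that Murphy \cite{Murphy} applied to final states for the nonlinear Schr\"odinger equation. Here the randomized object is the potential.

\begin{definition}[Randomization]\label{D} Fix $\rho\geq1$ and $c_0>0$, and let $B_n$ be the ball of radius $\rho$ about $n\in\Z^d$. Let $\varphi_n$ be bounded real functions, supported in $B_n$, such that
\begin{gather}
\|\varphi_n\|_{L^\infty}\to0\quad\text{as }|n|\to\infty,\label{A1}\\
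\Bigl|\int\varphi_n\,dx\Bigr|\geq c_0\|\varphi_n\|_{L^2}\quad\text{for all }n.\label{A2}
\end{gather}
Let $\eps_n$ be the coordinate functions on $\Omega=\{\pm1\}^{\Z^d}$, with the uniform product measure. We set
\[
V^\omega=\sum_n\eps_n(\omega)\varphi_n,\qquad H^\omega=-\Delta+V^\omega,\qquad \Gamma(x)=\E\,V^\omega(x)^2=\sum_n\varphi_n(x)^2.
\]
\end{definition}

\begin{remark} The choice $\varphi_n=v_n\varphi(\cdot-n)$, with $\varphi$ bounded and compactly supported, $\int\varphi\neq0$, and $v_n\to0$, gives \eqref{anderson} with random signs. The randomization of \cite{Murphy} corresponds to $\varphi_n=\psi_nV$ for a unit-scale partition of unity $\{\psi_n\}$. In that case \eqref{A2} holds, for instance, if $V>0$ takes comparable values at points a bounded distance apart.
\end{remark}

For a Schr\"odinger operator $H$ we write $D=\sgn(H)|H|^{1/2}$, and we put $D_0=\sqrt{-\Delta}$. On the positive spectral subspace, $e^{-itD}$ solves the wave equation $\partial_t^2u+Hu=0$.

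\begin{theorem}\label{T} Let $d\geq2$, let $V^\omega$ be as in Definition~\ref{D}, and suppose that
\begin{equation}\label{S}
\cS:=\int_{\R^d}\Gamma(x)\jp{x}^{1-d}\,dx<\infty.
\end{equation}
\begin{itemize}
\item[(i)] For every $g\in L^2(\R^d)$, the limits
\begin{equation}\label{wo}
W_\pm^\omega g=\lim_{t\to\pm\infty}e^{itD^\omega}e^{-itD_0}g
\end{equation}
exist in $L^2(\Omega;L^2(\R^d))$.
\item[(ii)] Almost surely, the a.c.\ part of $H^\omega$ is unitarily equivalent to $-\Delta$. In particular, $H^\omega$ has a.c.\ spectrum of infinite multiplicity at almost every positive energy.
\end{itemize}
\end{theorem}

The condition \eqref{S} is sharp for (i).

\begin{theorem}\label{T2} Let $d\geq 2$ and let $V^\omega$ be as in Definition~\ref{D}. Suppose that $\Gamma(x)\geq\gamma(|x|)$, where $\gamma\geq0$ and $\int_0^\infty\gamma(r)\,dr=\infty$. Then neither limit in \eqref{wo} exists for any $g\neq0$.
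\end{theorem}

\begin{remark} Take $\varphi_n=v_n\one_{n+[0,1)^d}$ with $v_n\to0$. Then \eqref{S} reads $\sum v_n^2\jp{n}^{1-d}<\infty$. This allows $v_n=1/\log(2+|n|)$ on a coordinate axis, so that $v$ need not belong to any $\ell^q$ with $q<\infty$. If $v_n=v(|n|)$ with $v$ decreasing, then the wave operators exist if and only if $\int^\infty v(r)^2\,dr<\infty$. In particular, they exist for every $v\in\ell^q$ with $q<2d$, while the envelope $v_n=(\jp{n}\log(2+|n|))^{-1/2}$ shows that this fails for $q=2d$.
\end{remark}

\begin{remark} Theorem~\ref{T} extends to $\sum g_n\varphi_n$ for independent symmetric $g_n$ with bounded variances, provided $g_n\|\varphi_n\|_{L^\infty}\to0$ almost surely. Indeed, one conditions on $(|g_n|)$ and applies the theorem to the functions $|g_n|\varphi_n$. For standard Gaussians it is enough that $\|\varphi_n\|_{L^\infty}=o((\log|n|)^{-1/2})$.
\end{remark}

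As in \cite{Murphy}, independent unit-scale pieces can be estimated one at a time and summed in $\ell^2$, and on each piece the $L^2$-norm controls the $L^1$-norm. In our setting, the wave scattered once by the cell $B_n$ is a Walsh coefficient of the solution, orthogonal to the waves scattered by all other cells. Each cell therefore acts as a separate point source. By \eqref{A2}, it radiates a definite amount.

We use this to prove that the averaged resolvent $\E(H^\omega-k^2)^{-1}$ decays at the \emph{exact} free rate $e^{-|x|\Im k}$, up to a power of $\Im k$ (Propositions~\ref{P:main} and~\ref{P:mean}). The new ingredient is a Combes--Thomas weight \cite{CT} that depends on the Walsh index. It has the critical slope on the mean of the solution, and at most half of that slope on every other coefficient. The resolvent bound shows that the averaged wave stays close to the free wave for all time. By unitarity, the wave itself then stays close in mean square.

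Several tools come from earlier work. The study of $e^{-ik|x|}(H-k^2)^{-1}f$ for complex $k$, the weighting of the energy identity by the phase of $k$, and the application to wave operators for the wave equation go back to Denisov \cite{Den04, Den08, Den19}. Treating a random operator as a single operator on $L^2(\Omega\times\R^d)$ is a standard device; see e.g.\ \cite{KS}. Our weight expresses, without any expansion, the familiar fact that an irreducible self-energy diagram covers each distance more than once.

\subsection*{Outline of the paper} Section~\ref{S:notation} fixes notation and records some standard facts. Section~\ref{S:proof} contains the weighted estimate and the proofs of Theorems~\ref{T} and~\ref{T2}. Section~\ref{S:remarks} treats the Schr\"odinger group and discusses the hypotheses.

\section{Notation and useful lemmas}\label{S:notation}

The notation $A\lesssim B$ means $A\leq CB$, where $C$ may depend on $d$, $\rho$, $c_0$, and a fixed compact interval $I\subset(0,\infty)$. Further dependence is shown by subscripts. We write $\|\cdot\|$ and $\jp{\cdot,\cdot}$ for the norm and inner product of $L^2(\R^d)$, the latter being linear in the second argument. We put $\HH=L^2(\Omega;L^2(\R^d))$.

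Throughout, $k=\kappa+i\eta$ with $\kappa\in I$ and $0<|\eta|\leq1$, and $dA$ denotes area measure in $k$. For any self-adjoint $H$ we have $\|(H-k^2)^{-1}\|\lesssim|\eta|^{-1}$.

\subsection{The free equation}

\begin{lemma}\label{L:free} If $f\in C_c^\infty(\R^d)$, then
\begin{equation}\label{free1}
|(-\Delta-k^2)^{-1}f(x)|\lesssim_f\jp{x}^{-\frac{d-1}2}e^{-|\eta||x|}.
\end{equation}
If $g\in L^2(\R^d)$, then
\begin{equation}\label{free2}
\lim_{L\to\infty}\ \sup_{t\geq0}\ \bigl\|\one_{\{||x|-t|\geq L\}}e^{-itD_0}g\bigr\|=0.
\end{equation}
\end{lemma}

\begin{proof} The first bound follows from the asymptotics of the Hankel function in the free resolvent kernel. For the second, we may assume by density that $\widehat g\in C_c^\infty(\R^d\setminus\{0\})$. Stationary phase on the sphere and integration by parts in the radial frequency then give $|e^{-itD_0}g(x)|\lesssim_g\jp{x}^{-\frac{d-1}2}\jp{|x|-t}^{-2}$ for $t\geq0$.
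\end{proof}

\subsection{Functional calculus and local perturbations} In this subsection, all potentials are real and bounded. The first lemma is a form of the Helffer--Sj\"ostrand formula \cite{HS}.

\begin{lemma}\label{L:HS} Let $h\in C_c^\infty(\R)$ be supported in $I$, and let $0<\eta_0\leq1$. There is a smooth function $a$, supported in $\{\kappa\in I,\ |\eta|\leq\eta_0\}$, with $|a(k)|\lesssim_{h,\eta_0}|\eta|^4$, such that for every $H=-\Delta+V$ and $t\in\R$,
\begin{equation}\label{HS}
h(D)e^{-itD}=\int a(k)e^{-itk}(H-k^2)^{-1}\,dA(k).
\end{equation}
In particular, $\|h(D)-h(D_0)\|\lesssim_h\|V\|_{L^\infty}$.
\end{lemma}

\begin{proof} Let $\sigma\in C_c^\infty(-1,1)$ equal $1$ near $0$, and put
\[
\tilde h(k)=\sigma(\eta/\eta_0)\sum_{j=0}^4h^{(j)}(\kappa)\frac{(i\eta)^j}{j!},\qquad a=\tfrac2\pi k\,\bar\partial\tilde h.
\]
Apply the Cauchy--Pompeiu formula to $\tilde h(k)e^{-itk}$, and use
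\[
\frac{2k}{s^2-k^2}=\frac1{s-k}+\frac1{-s-k}.
\]
This shows that $\int a(k)e^{-itk}(\lambda-k^2)^{-1}dA$ equals $h(\sqrt\lambda)e^{-it\sqrt\lambda}$ for $\lambda>0$, and vanishes for $\lambda\leq0$. The spectral theorem gives \eqref{HS}. The last claim follows from the resolvent identity.
\end{proof}

\begin{lemma}[Birman--Kato]\label{L:BK} Let $H=-\Delta+V$ and $H'=-\Delta+V'$, where $V-V'$ has compact support. Then $e^{itD}e^{-itD'}g$ converges as $t\to\infty$ for every $g$ in the a.c.\ subspace of $H'$.
\end{lemma}

\begin{proof} For a ball $B$, the operators $\one_Be^{-H/2}$ and $\one_Be^{-H'/2}$ are trace class \cite[Section~B.9]{SimonSG}. By Duhamel's formula, so is $e^{-H}-e^{-H'}$. Now apply the invariance principle for trace class perturbations \cite[Theorem~XI.11]{ReedSimon} to the function $\mu\mapsto-\sgn(\log\mu)|\log\mu|^{1/2}$ on $(0,1)\cup(1,\infty)$.
\end{proof}

\subsection{Walsh expansions} The letter $S$ denotes a finite subset of $\Z^d$, and $\eps_S=\prod_{n\in S}\eps_n$. Every $u\in\HH$ has an expansion
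\[
u=\sum_S\eps_Su_S,\qquad\|u\|_\HH^2=\sum_S\|u_S\|^2,\qquad u_\emptyset=\E u.
\]
Write $S\triangle n$ for the symmetric difference of $S$ and $\{n\}$. Since $\eps_n\eps_S=\eps_{S\triangle n}$, the equation $(H^\omega-k^2)u=F$ is equivalent to the system
\begin{equation}\label{system}
(-\Delta-k^2)u_S+\sum_n\varphi_nu_{S\triangle n}=F_S.
\end{equation}
We put $M=\|\sum_n|\varphi_n|\|_{L^\infty}$.

We let $H_N^\omega$, $D_N^\omega$, $\Gamma_N$, $M_N$, $\cS_N$ denote the objects obtained by replacing $\varphi_n$ with $0$ for $|n|<N$. Then $M_N\to0$ by \eqref{A1}, and $\cS_N\to0$ if \eqref{S} holds. We often omit $\omega$.

\section{Proofs of Theorems~\ref{T} and~\ref{T2}}\label{S:proof}

We first prove a weighted estimate for the system \eqref{system}. We then derive bounds for the averaged resolvent and pass to the time-dependent problem.

\subsection*{The weighted estimate} Fix $R\geq2\rho$ and let $r_R(x)=\min\{|x|,R\}$. Define
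\[
w_S(x)=\tfrac12\Bigl(\max_{y\in S\cup\{x\}}r_R(y)+\min_{y\in S\cup\{x\}}r_R(y)\Bigr),\qquad b_S=\nabla w_S.
\]
These functions are Lipschitz, take values in $[0,R]$, and satisfy
\begin{equation}\label{weights}
w_\emptyset=r_R,\qquad|b_S|\leq\tfrac12\ \text{ if }S\neq\emptyset,\qquad|w_S-w_{S\triangle n}|\leq\rho\ \text{ on }B_n.
\end{equation}
For the second property, let $\alpha\leq\beta$ be the extreme values of $r_R$ on $S$. Then $2w_S$ equals $r_R+\beta$, $\alpha+\beta$, or $\alpha+r_R$, according as $r_R(x)$ lies below, in, or above $[\alpha,\beta]$. For the third, note that if $x\in B_n$, then adjoining $n$ to a set containing $x$ changes the maximum and the minimum of $r_R$ by at most $\rho$.

Given $u\in L^2(\Omega;H^2(\R^d))$ and $\eta>0$, let $F=(H^\omega-k^2)u$ and put
\[
U_S=e^{\eta w_S}u_S,\qquad G_S=e^{\eta w_S}F_S,\qquad Z=e^{-ikr_R}u_\emptyset=e^{-i\kappa r_R}U_\emptyset.
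\]
We measure these with
\begin{align*}
\cE&=\|\nabla Z\|^2+\int_{|x|>R}|Z|^2\,dx,& X^2&=\int\Gamma|Z|^2\,dx=\sum_n\|\varphi_nU_\emptyset\|^2,\\
Y^2&=\sum_{S\neq\emptyset}\|U_S\|_{H^1}^2,& G_*^2&=\sum_{S\neq\emptyset}\|G_S\|^2.
\end{align*}
All four quantities are finite because the weights are bounded.

\begin{proposition}\label{P:main} There exist $N_0$ and $\delta,\eta_0\in(0,1]$, depending only on $d,\rho,c_0,I$, with the following property. Suppose that
\begin{equation}\label{small}
\varphi_n=0\ \text{ for }|n|<N_0,\qquad M\leq\delta.
\end{equation}
Then for $\kappa\in I$, $0<\eta\leq\eta_0$, and all $R\geq 2\rho$ and $u$ as above,
\begin{equation}\label{main}
\cE+X^2+Y^2\lesssim\eta^{-1}\Bigl|\sum_S\jp{U_S,G_S}\Bigr|+G_*^2.
\end{equation}
\end{proposition}

\begin{proof} Testing \eqref{system} against $e^{\eta w_S}\xi$, with $\xi\in H^1$, gives
\begin{equation}\label{weak}
q_S(\xi,U_S)+\sum_n\int\varphi_ne^{\eta(w_S-w_{S\triangle n})}\,\bar\xi\,U_{S\triangle n}\,dx=\jp{\xi,G_S},
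\end{equation}
where
\[
q_S(\xi,U)=\int\Bigl[(\nabla\bar\xi+\eta b_S\bar\xi)\cdot(\nabla U-\eta b_SU)-k^2\bar\xi U\Bigr]\,dx.
\]

\emph{Step 1: an energy inequality.} We claim that
\begin{equation}\label{step1}
\cE+Y^2\lesssim XY+MY^2+\eta^{-1}\Bigl|\sum_S\jp{U_S,G_S}\Bigr|.
\end{equation}
With $J=\int b_S\cdot\Im(\bar U\nabla U)\,dx$, we have
\begin{align*}
\Re q_S(U,U)&=\|\nabla U\|^2-\eta^2\|b_SU\|^2-(\kappa^2-\eta^2)\|U\|^2,\\
\Im q_S(U,U)&=2\eta J-2\kappa\eta\|U\|^2.
\end{align*}
Since $\|(\nabla-i\kappa b_S)U\|^2=\|\nabla U\|^2-2\kappa J+\kappa^2\|b_SU\|^2$, it follows that
\begin{equation}\label{identity}
-\eta^{-1}\Im\bigl(\bar k\,q_S(U,U)\bigr)=\|(\nabla-i\kappa b_S)U\|^2+|k|^2\int(1-|b_S|^2)|U|^2\,dx.
\end{equation}
Take $U=U_S$. For $S=\emptyset$, the right side equals $\|\nabla Z\|^2+|k|^2\int_{|x|>R}|Z|^2\gtrsim\cE$. For $S\neq\emptyset$, it is $\gtrsim\|U_S\|_{H^1}^2$ because $|b_S|\leq\frac12$.

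Now put $\xi=U_S$ in \eqref{weak} and sum over $S$. Let $P$ denote the total contribution of the potential. For $n\notin S$, group the terms indexed by $(S,n)$ and $(S\cup\{n\},n)$. With $\mu=w_S-w_{S\cup\{n\}}$ and $p=\bar U_SU_{S\cup\{n\}}$, they add up to
\[
\int\varphi_n\bigl(2\cosh(\eta\mu)\Re p+2i\sinh(\eta\mu)\Im p\bigr)\,dx.
\]
As $|\mu|\leq\rho$ on the support of $\varphi_n$, the imaginary part carries a factor of $\eta$. Therefore
\[
\eta^{-1}|\Im(\bar kP)|\lesssim\sum_n\sum_{S\not\ni n}\int|\varphi_n||U_S||U_{S\cup\{n\}}|\,dx\leq XY+MY^2,
\]
where $XY$ bounds the terms with $S=\emptyset$. Together with \eqref{identity}, this proves \eqref{step1}.

\emph{Step 2: each cell radiates.} We next show that if $N_0$ is large and $\eta_0$ is small, then for all sufficiently small $\tau>0$,
\begin{equation}\label{step2}
X\lesssim\bigl(\tau^{1/2}+(\eta+M)\tau^{-1/2}\bigr)Y+\tau^{-1/2}G_*+M\cE^{1/2},
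\end{equation}
with a constant independent of $\tau$.

First consider the cells with $|n|+\rho>R$. They lie in $\{|x|>R-2\rho\}$. For $r>0$ and a unit vector $\theta$, we have
\[
|Z(r\theta)|^2\leq2|Z((r+2\rho)\theta)|^2+4\rho\int_r^{r+2\rho}|\nabla Z(s\theta)|^2\,ds.
\]
Integrating gives $\int_{|x|>R-2\rho}|Z|^2\lesssim\cE$. These cells thus contribute $O(M^2\cE)$ to $X^2$.

Now let $N_0\leq|n|\leq R-\rho$, where $N_0\geq 2\rho$, and put $\theta=n/|n|$. Let $0<\nu\leq\frac12\min I$ be a constant to be fixed below. For $0<\tau\leq\nu/2$, define
\[
Q=\{\zeta\in\R^d:|\zeta-\kappa\theta|\leq\nu,\ ||\zeta|-\kappa|\leq\tau\},\qquad\xi_n(x)=\frac1{|Q|}\int_Qe^{i\zeta\cdot(x-n)}\,d\zeta.
\]
Then $|Q|\gtrsim_\nu\tau$, so Plancherel's theorem gives
\begin{equation}\label{xi}
\|\xi_n\|_{H^1}\lesssim_\nu\tau^{-1/2},\qquad\|(\Delta+\kappa^2)\xi_n\|\lesssim_\nu\tau^{1/2}.
\end{equation}
We use \eqref{weak} with $S=\{n\}$ and $\xi=\xi_n$. The one term that involves $U_\emptyset$ is
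\[
T_n=\int\varphi_n\Theta_nZ\,dx,\qquad\Theta_n=e^{\eta(w_{\{n\}}-w_\emptyset)}\,\bar\xi_n\,e^{i\kappa|x|}.
\]

We first bound $T_n$ from below. On $B_n$ we have
\[
|\xi_n-e^{i\kappa\theta\cdot(x-n)}|\leq\nu\rho,\qquad\bigl||x|-|n|-\theta\cdot(x-n)\bigr|\leq\rho^2/|n|.
\]
Hence $|\Theta_n-e^{i\kappa|n|}|\lesssim\nu+\eta_0+N_0^{-1}$ there. We fix $\nu$ and $N_0$, and restrict $\eta_0$, so that this difference is at most $\frac12c_0|B_n|^{-1/2}$. By \eqref{A2} and H\"older's inequality on $B_n$,
\[
\Bigl|\int\varphi_n\Theta_n\,dx\Bigr|\geq\tfrac12c_0\|\varphi_n\|.
\]
Let $z_n$ be the mean of $Z$ over $B_n$. Poincar\'e's inequality now gives
\[
|z_n|\|\varphi_n\|\lesssim|T_n|+M\|\nabla Z\|_{L^2(B_n)},
\]
and a second application of it gives
\begin{equation}\label{lower}
\|\varphi_nZ\|\lesssim|T_n|+M\|\nabla Z\|_{L^2(B_n)}.
\end{equation}

For the upper bound, note that
\[
q_{\{n\}}(\xi_n,U)=-\jp{(\Delta+\kappa^2)\xi_n,U}+O\bigl(\eta\|\xi_n\|_{H^1}\|U\|_{H^1}\bigr).
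\]
Thus \eqref{weak}, \eqref{weights}, and \eqref{xi} yield
\[
|T_n|\lesssim(\tau^{1/2}+\eta\tau^{-1/2})\|U_{\{n\}}\|_{H^1}+\tau^{-1/2}\Bigl(\|G_{\{n\}}\|+\Bigl\|\sum_{j\neq n}|\varphi_j||U_{\{n,j\}}|\Bigr\|\Bigr).
\]
By Cauchy--Schwarz, the square of the last norm is at most $M^2\sum_{j\neq n}\|U_{\{n,j\}}\|^2$. The sum of these over $n$ is at most $2M^2Y^2$. We insert the bound for $T_n$ into \eqref{lower} and sum the squares over $n$. Since the balls $B_n$ have bounded overlap, we obtain \eqref{step2}.

\emph{Step 3: conclusion.} Substituting \eqref{step2} into \eqref{step1} gives
\begin{align*}
\cE+Y^2&\lesssim\bigl(\tau^{1/2}+(\eta+M)\tau^{-1/2}\bigr)Y^2+M\cE^{1/2}Y\\
&\quad+\tau^{-1/2}G_*Y+\eta^{-1}\Bigl|\sum_S\jp{U_S,G_S}\Bigr|.
\end{align*}
Choose $\tau$ small, and then $\eta_0$ and $\delta$ small in terms of $\tau$. The first two terms on the right can then be absorbed on the left. Young's inequality handles the third, and we obtain \eqref{main} for $\cE+Y^2$. The bound for $X^2$ follows from \eqref{step2}.
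\end{proof}

\subsection*{The averaged resolvent} For $f\in C_c^\infty(\R^d)$, write
\[
u_k=(H^\omega-k^2)^{-1}f,\qquad u_k^0=(-\Delta-k^2)^{-1}f.
\]
Then $(H^\omega-k^2)(u_k-u_k^0)=-V^\omega u_k^0$. By \eqref{free1}, for either sign of $\eta$,
\begin{equation}\label{trivial}
\|u_k-u_k^0\|_\HH\lesssim|\eta|^{-1}\Bigl(\sum_n\|\varphi_nu_k^0\|^2\Bigr)^{1/2}\lesssim_f|\eta|^{-1}\cS^{1/2}.
\end{equation}
After averaging, we can improve this by the full exponential factor.

\begin{proposition}\label{P:mean} Assume \eqref{small}, and let $\kappa\in I$ and $0<\eta\leq\eta_0$. Then for $R\geq2\rho$,
\begin{equation}\label{mean1}
\bigl\|\one_{\{|x|>R\}}(\E u_k-u_k^0)\bigr\|\lesssim_f\eta^{-1}e^{-\eta R}\cS^{1/2}.
\end{equation}
Moreover, whether or not $\cS$ is finite, $Z_k=e^{-ik|x|}\E u_k$ satisfies
\begin{equation}\label{mean2}
\int\bigl(|\nabla Z_k|^2+\Gamma|Z_k|^2\bigr)\,dx\lesssim_f\eta^{-2}.
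\end{equation}
\end{proposition}

\begin{proof} For \eqref{mean1}, apply Proposition~\ref{P:main} to $u=u_k-u_k^0$. The only nonzero coefficients of $F$ are $F_{\{n\}}=-\varphi_nu_k^0$. On $B_n$ we have $w_{\{n\}}\leq|x|+\rho$, so \eqref{free1} gives $G_*^2\lesssim_f\cS$. Since $G_\emptyset=0$, the estimate \eqref{main} becomes
\[
\cE+Y^2\lesssim\eta^{-1}YG_*+G_*^2.
\]
Hence $\cE\lesssim_f\eta^{-2}\cS$. As $|Z|=e^{\eta R}|\E u|$ for $|x|>R$, this implies \eqref{mean1}.

For \eqref{mean2}, take $u=u_k$. Now $F_\emptyset=f$ is the only nonzero coefficient, so $G_*=0$. Because $f$ has compact support,
\[
|\jp{U_\emptyset,G_\emptyset}|\lesssim_f\|\E u_k\|\lesssim_f\eta^{-1}
\]
uniformly in $R$. Since $Z=Z_k$ for $|x|<R$, we obtain \eqref{mean2} by letting $R\to\infty$ in \eqref{main}.
\end{proof}

\subsection*{Wave operators} We now show that the tail of the potential has a small effect on the wave group, uniformly in time.

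\begin{proposition}\label{P:time} Assume \eqref{S}. Then for every $g\in L^2(\R^d)$,
\[
\lim_{N\to\infty}\ \sup_{t\geq0}\ \|e^{-itD_N}g-e^{-itD_0}g\|_\HH=0.
\]
\end{proposition}

\begin{proof} By density, we may take $g=h(D_0)f$ with $f\in C_c^\infty(\R^d)$ and $h\in C_c^\infty(0,\infty)$. Choose $I$ containing the support of $h$. For large $N$, the operator $H_N$ satisfies \eqref{small}. Put
\[
z(t)=e^{-itD_0}g,\qquad v(t)=h(D_N)e^{-itD_N}f.
\]
By Lemma~\ref{L:HS}, we have $\|v(t)-e^{-itD_N}g\|\lesssim_{f,h}M_N$ and
\[
\E v(t)-z(t)=\int a(k)e^{-itk}(\E u_k-u_k^0)\,dA(k),
\]
where $u_k$ is formed with $H_N$.

Fix $L>0$ and restrict this identity to $\{|x|>t-L\}$. Recall that $|e^{-itk}|=e^{t\eta}$. If $\eta>0$ and $t-L\geq2\rho$, we use \eqref{mean1} with $R=t-L$. In all other cases $e^{t\eta}\leq e^{L+2\rho}$, and we use \eqref{trivial}. Since $|a(k)|\lesssim_h|\eta|^4$, we find that
\[
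\sup_{t\geq0}\bigl\|\one_{\{|x|>t-L\}}(\E v(t)-z(t))\bigr\|\lesssim_{f,h,L}\cS_N^{1/2}.
\]
By unitarity,
\begin{align*}
\|e^{-itD_N}g-z(t)\|_\HH^2&=2\Re\jp{z(t),z(t)-\E e^{-itD_N}g}\\
&\leq C_{f,h,L}\bigl(M_N+\cS_N^{1/2}\bigr)+4\|g\|\,\bigl\|\one_{\{|x|\leq t-L\}}z(t)\bigr\|.
\end{align*}
Take the supremum over $t\geq0$, let $N\to\infty$, and then let $L\to\infty$ using \eqref{free2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}] Complex conjugation exchanges the two limits in \eqref{wo}, so we consider only $t\to+\infty$. Write
\[
W(t)=e^{itD}e^{-itD_0},\qquad W_N(t)=e^{itD_N}e^{-itD_0},\qquad A_N(t)=e^{itD}e^{-itD_N}.
\]
Fix $g$, and let $e_N=\sup_{t\geq0}\|W_N(t)g-g\|_\HH$. By Proposition~\ref{P:time}, $e_N\to0$.

We first show that $g$ is close to the a.c.\ subspace of $H_N^\omega$. For positive integers $T$, let
\[
K_T=\frac1T\int_0^TW_N(t)\,dt,\qquad\ell_N(\omega)=\liminf_{T\to\infty}\|K_Tg-g\|.
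\]
Fatou's lemma gives $\E\ell_N^2\leq e_N^2$. For fixed $\omega$, choose a sequence of $T$ realizing the lower limit along which $K_T$ converges weakly to an operator $K$. Since $e^{isD_N}K_Te^{-isD_0}-K_T=O(|s|/T)$, we have $e^{isD_N}K=Ke^{isD_0}$ for all $s$. Thus $Kg$ lies in the a.c.\ subspace of $H_N^\omega$, and $\|Kg-g\|\leq\ell_N(\omega)$.

By Lemma~\ref{L:BK}, $A_N(t)Kg$ converges. Hence, for each $\omega$,
\[
\limsup_{s,t\to\infty}\|A_N(t)g-A_N(s)g\|\leq2\ell_N(\omega).
\]
The norms on the left are bounded by $2\|g\|$, so we may apply the reverse Fatou lemma. As $W(t)=A_N(t)W_N(t)$, we conclude that
\[
\limsup_{s,t\to\infty}\|W(t)g-W(s)g\|_\HH\leq4e_N.
\]
Letting $N\to\infty$ proves (i).

For (ii), a diagonal argument gives a sequence $t_j\to\infty$ with the following property. Almost surely, for every rational $s$ and every $g$ in a countable dense set, $W(t_j+s)g$ converges to a limit independent of $s$. For such $\omega$, the unitary operators $W(t_j+s)$ converge strongly to an isometry $W_+^\omega$. From $W(t+s)=e^{isD}W(t)e^{-isD_0}$ and continuity, we get
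\begin{equation}\label{intertwine}
e^{isD^\omega}W_+^\omega=W_+^\omega e^{isD_0}\quad\text{for all }s\in\R.
\end{equation}
The range of $W_+^\omega$ therefore reduces $H^\omega$, and on it $H^\omega$ is unitarily equivalent to $-\Delta$.

For $d\geq2$, the operator $-\Delta$ has a.c.\ spectrum of countably infinite multiplicity on $[0,\infty)$. This is the largest multiplicity possible on a separable space. Since $V^\omega\to0$ at infinity, the negative spectrum of $H^\omega$ is discrete. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}] By conjugation, it is enough to consider $t\to+\infty$. Suppose that $W(t)g$ converges in $\HH$ for some $g\neq0$. The set of all $g$ for which it converges is a closed subspace invariant under $e^{isD_0}$, $s\in\R$, and hence under the spectral projections of $D_0$. We may therefore assume that $\|g\|=1$ and $h(D_0)g=g$, where $h\in C_c^\infty(0,\infty)$ and $0\leq h\leq1$. Choose $I$ containing the support of $h$. Fix $N$ so large that $H_N$ satisfies \eqref{small} and $\|h(D_N)-h(D_0)\|\leq\frac1{10}$.

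As in \eqref{intertwine}, the limit of $W(t)g$ almost surely has the same spectral measure for $D^\omega$ as $g$ has for $D_0$. It thus lies in the a.c.\ subspace of $H^\omega$. By Lemma~\ref{L:BK} and dominated convergence, $W_N(t)g$ also converges in $\HH$. So for some large $s$, the function $g_s=e^{-isD_0}g$ satisfies
\[
\|e^{-itD_N}g_s-e^{-itD_0}g_s\|_\HH=\|W_N(s+t)g-W_N(s)g\|_\HH\leq\tfrac1{10}\quad\text{for all }t\geq0.
\]
Choose $f\in C_c^\infty(\R^d)$ with $\|f-g_s\|\leq\frac1{10}$, and let $v(t)=h(D_N)e^{-itD_N}f$. Then $\|\E v(t)-e^{-itD_0}g_s\|\leq\frac3{10}$. By \eqref{free2}, there is an $L$ such that
\begin{equation}\label{contra}
\bigl\|\one_{\{||x|-t|<L\}}\E v(t)\bigr\|\geq\tfrac12\quad\text{for all }t\geq0.
\end{equation}

We show that \eqref{mean2} rules this out. With $Z_k$ formed from $H_N$, define
\[
p(r)=\int\eta^4\|Z_k\|_{L^2(|x|=r)}^2\,dA(k),\qquad m(r)=\int\eta^4\|\nabla Z_k\|_{L^2(|x|=r)}^2\,dA(k),
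\]
where the integrals are over $\kappa\in I$ and $0<\eta\leq\eta_0$. Since $\Gamma_N=\Gamma$ for $|x|>N+\rho$, the bound \eqref{mean2} gives
\[
\int_{N+\rho}^\infty\bigl(\gamma(r)p(r)+m(r)\bigr)\,dr<\infty.
\]
The function $\gamma$ is essentially bounded and has infinite integral. Hence $p(r_j)\to0$ along some sequence $r_j\to\infty$. For $|r-r_j|\leq L$ and $r_j\geq2L$, the fundamental theorem of calculus along rays gives
\[
p(r)\lesssim p(r_j)+L\int_{r_j-L}^{r_j+L}m(r')\,dr',
\]
and the right side tends to zero as $j\to\infty$.

Finally, $|e^{-itk}\E u_k|\lesssim_L|Z_k|$ when $\eta>0$ and $||x|-t|<L$. Thus \eqref{HS} and Cauchy--Schwarz yield
\[
\bigl\|\one_{\{||x|-t|<L\}}\E v(t)\bigr\|\lesssim_{f,h,L}\Bigl(\int_{t-L}^{t+L}p(r)\,dr\Bigr)^{1/2}+\int_0^1y^3e^{-ty}\,dy,
\]
where the last term comes from $\eta<0$. The right side tends to zero along $t=r_j$, contradicting \eqref{contra}.
\end{proof}

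\section{Remarks}\label{S:remarks}

The operators $W_\pm^\omega$ also solve the final-state problem for the Schr\"odinger group, provided one averages in time. This is an instance of the invariance principle, and we include the short proof.

\begin{proposition} Under the hypotheses of Theorem~\ref{T}, for every $g\in L^2(\R^d)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\E\,\|e^{-itH^\omega}W_+^\omega g-e^{it\Delta}g\|^2\,dt=0.
\]
\end{proposition}

\begin{proof} Define $B:L^2(\R^d)\to\HH$ by $Bg=W_+g-g$. By \eqref{intertwine}, the integrand equals $\|Be^{it\Delta}g\|_\HH^2$. Also, for every $g$,
\begin{equation}\label{Bdecay}
\|Be^{-itD_0}g\|_\HH=\|W_+g-W(t)g\|_\HH\to0\quad\text{as }t\to\infty.
\end{equation}
By density, we may assume that $g=\one_J(D_0)g$ for a compact interval $J\subset(0,\infty)$. Let $I$ contain $J$ in its interior. We use Plancherel's theorem in $t$, with the damping factor $e^{-\eta t}$ and $\eta=1/T$. Energies outside $\{\kappa^2:\kappa\in I\}$ contribute $O(\eta)$, so it suffices to prove that
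\begin{equation}\label{abel}
\eta\int_I\|B(D_0^2-\kappa^2-i\eta)^{-1}g\|_\HH^2\,d\kappa\to0\quad\text{as }\eta\to0.
\end{equation}

Divide $J$ into finitely many intervals $J_j$ of length at most $\beta$. Pick $\lambda_j\in J_j$ and put $g_j=\one_{J_j}(D_0)g$. For $\lambda\in J_j$ and $\kappa\in I$,
\[
\Bigl|\frac1{\lambda^2-\kappa^2-i\eta}-\frac1{2\lambda_j(\lambda-\kappa)-i\eta}\Bigr|\lesssim1+\frac\beta{|\lambda-\kappa|+\eta}.
\]
By the spectral theorem, the left side of \eqref{abel} is therefore at most
\[
C(\eta+\beta^2)\|g\|^2+C_\beta\sum_j\eta\int_\R\bigl\|B\bigl(D_0-\kappa-\tfrac{i\eta}{2\lambda_j}\bigr)^{-1}g_j\bigr\|_\HH^2\,d\kappa.
\]
Each term in the sum tends to zero by Plancherel's theorem and \eqref{Bdecay}. Letting $\beta\to0$ completes the proof.
\end{proof}

We have not proved that the time average can be removed, or that the limits in \eqref{wo} hold almost surely rather than in mean square. We also make no claim about completeness of the wave operators or about embedded singular spectrum. Theorem~\ref{T2} rules out the wave operators \eqref{wo}, but it does not rule out a.c.\ spectrum.

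Finally, \eqref{A1} and \eqref{A2} are not part of Simon's condition \eqref{simon}, and we do not know whether they can be dropped. The proof of Proposition~\ref{P:main} uses \eqref{A1} only through the smallness condition \eqref{small}, which is why no rate of decay is needed. Hypothesis \eqref{A2} enters only in Step~2, where it ensures that each cell radiates. Heuristically, a profile $\varphi_n$ that oscillates very rapidly radiates almost nothing. It acts instead as an attractive potential that is quadratic in $\varphi_n$, and random signs cannot cancel such an effect.

\end{document}
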